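\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\x}{\mathbf x}\newcommand{\y}{\mathbf y}\newcommand{\ba}{\mathbf a}
\newcommand{\bn}{\mathbf n}\newcommand{\be}{\mathbf e}\newcommand{\bv}{\mathbf v}
\newcommand{\fa}{\mathfrak a}\newcommand{\fd}{\mathfrak d}\newcommand{\fe}{\mathfrak e}
\newcommand{\fn}{\mathfrak n}\newcommand{\fp}{\mathfrak p}\newcommand{\fs}{\mathfrak s}
\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}\newcommand{\cR}{\mathcal R}
\newcommand{\ve}{\varepsilon}\newcommand{\Nm}{\mathrm N}
\renewcommand{\rho}{\varrho}\renewcommand{\le}{\leqslant}\renewcommand{\ge}{\geqslant}
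\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Br}{Br}\DeclareMathOperator{\cores}{cores}

\begin{document}

\title[The divisor problem for products of quartic forms]
{The divisor problem for products of binary quartic forms and incomplete norm forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the average order of the divisor function on a product of arbitrarily
many binary quartic forms, evaluated at pairwise independent pairs of linear
forms. Incomplete norm forms of degree at most $2r$ in $r$ variables are also
allowed as factors. A twisted version shows that the Brauer--Manin obstruction
controls rational points on a class of conic bundles whose discriminant has
arbitrarily many cubic components.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For $1\le i\le k$ let $G_i$ be a form in $r_i$ variables with integer
coefficients, and let $\phi_i:\Z^n\to\Z^{r_i}$ be a linear map. Put
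\[
F(\x)=G_1(\phi_1\x)\cdots G_k(\phi_k\x).
\]
Given a region $\cR\subset\R^n$, we seek an asymptotic formula for
\[
T(X)=\sum_{\substack{\x\in\Z^n\cap X\cR\\ F(\x)\ne0}}\tau(|F(\x)|),
\]
where $\tau$ counts divisors. By a \emph{norm form} we mean a form that is
irreducible over $\Q$ and proportional to
$\Nm_{K/\Q}(\omega_1y_1+\dots+\omega_ry_r)$, with $\omega_1,\dots,\omega_r\in K$
linearly independent over $\Q$. It is \emph{incomplete} if $r<[K:\Q]$.
The following hypotheses are in force throughout.
\begin{enumerate}
\item[(H1)] $\cR$ is bounded, open and convex.
\item[(H2)] Each $\phi_i$ has rank $r_i$, and $(\phi_i,\phi_j)$ has rank
$r_i+r_j$ for $i\ne j$.
\item[(H3)] Each $G_i$ is a norm form or a binary form without repeated factors,
and $1\le\deg G_i\le 2r_i$.
\end{enumerate}
Let $d_1,\dots,d_m$ be the degrees of the irreducible factors of $F$ over $\Q$,
and let $\rho_F(a)$ be the number of zeros of $F$ modulo $a$. Our main result is
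the following.

\begin{thm}\label{main}
Assume \textup{(H1)--(H3)} and let $\ve>0$. For $X\ge2$ we have
\[
T(X)=d_1\cdots d_m\,C_F\vol(\cR)X^n(\log X)^m+O\big(X^n(\log X)^{m-1+\ve}\big),
\]
where the implied constant depends on $\ve$, $\cR$, the $G_i$ and the $\phi_i$, and
\[
C_F=\prod_p\Big(1-\frac1p\Big)^m\sum_{\nu\ge0}\frac{\rho_F(p^\nu)}{p^{n\nu}}>0 .
\]
\end{thm}

The degree of $F$ is not bounded in terms of $n$. For example, if
$G_1,\dots,G_k$ are any irreducible binary quartic forms and $|\cdot|$ is the
maximum norm, then
\begin{equation}\label{example}
\sum_{\substack{\y,\mathbf h\in\Z^2\\|\y|,|\mathbf h|<X}}
\tau\big(|G_1(\y+\mathbf h)\,G_2(\y+2\mathbf h)\cdots G_k(\y+k\mathbf h)|\big)
\sim 4^kC_F(2X)^4(\log X)^k
\end{equation}
for every $k$, the terms with vanishing product being omitted.

Two methods have been applied to sums of this kind. The first counts points in
lattices. For a single binary form it gave the theorems of Greaves \cite{Gr} in
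degree $3$, of Daniel \cite{Da} for irreducible quartics, and of de la Bret\`eche
and Browning \cite{BB} for quartics $L_1L_2Q$. The last of these led to a case of
Manin's conjecture for smooth quartic del Pezzo surfaces \cite{BB2}. Twisted
sums are treated in \cite{HB,BT,FS}, and Leung and Pandey \cite{LP} have recently
saved a power of $X$ for $x^4+y^4$ by other means. The lattice method needs
$\deg F\le 2n$, so it reaches \eqref{example} only for $k\le2$.

The second method is that of Green and Tao \cite{GT1}. Matthiesen \cite{Ma} used
it for the divisor function on any number of linear forms, and Browning,
Matthiesen and Skorobogatov \cite{BMS} applied it to conic bundles. It has since
been extended to linear forms over number fields \cite{Ka} and to systems
containing a binary quadratic form \cite{GS,AW}. In these works the non-linear
factors are complete norm forms, whose argument runs over a lattice of full rank
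in a number field. An irreducible binary quartic form involves only about $X^2$
of the $X^4$ integers of size $X$ in its field.

Theorem~\ref{main} combines the ranges of the two methods. There may be any
number of factors, and each may have the largest degree that the lattice method
allows for it alone. The case $k=1$, $n=2$ includes the main theorem of \cite{BB},
and the case $r_i=\deg G_i=1$ is the setting of \cite{Ma}. To our knowledge
\eqref{example} is new for every $k\ge3$, even for cubic forms. On the other
hand, (H2) is essential to the proof. We obtain nothing for a binary form of
degree at least $5$ with a non-linear factor, and the divisor problem for
irreducible binary quintic forms remains open.

\section{Method and other results}

Choose number fields $K_j$ of degree $d_j$ and linear forms
$\ell_j\in\cO_{K_j}[\x]$ such that
\[
F_0(\x):=\prod_{j=1}^m\Nm_{K_j/\Q}\,\ell_j(\x)=c_0F(\x).
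\]
Let $J_i$ be the set of indices $j$ belonging to $G_i$. After scaling we may
assume that $c_0$ is a squarefull integer, and that for $j\in J_i$ the form
$\ell_j$ is a linear form in $\phi_i\x$ with coefficients in $\cO_{K_j}$. Put
$d=\deg F$. By (H2) and (H3), the $d$ conjugates of the $\ell_j$ are pairwise
non-proportional.

An \emph{ideal} $\fd=(\fd_1,\dots,\fd_m)$ will be an ideal of finite index
$\Nm\fd$ in $\prod_j\cO_{K_j}$. When $F(\x)\ne0$ we identify
$\ell(\x)=(\ell_1(\x),\dots,\ell_m(\x))$ with the ideal it generates. We set
\[
\Lambda(\fd)=\{\x\in\Z^n:\ell(\x)\in\fd\},\qquad \rho(\fd)=1/\det\Lambda(\fd),
\]
and write $\rho(\fd;q,\ba)$ for the density of $\Lambda(\fd)\cap(\ba+q\Z^n)$ in
$\Z^n$. We take $X$ large and $0<\ve<1/2$, and put
\[
\cL=\log X,\qquad Z=\exp(\cL^{\ve}).
\]
A box is a product of intervals. All our results rest on the following level of
distribution.

\begin{thm}\label{level}
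Let $A>0$. Suppose that $1\le D_j\le X^{d_j/2}Z$ for all $j$ and that
\begin{equation}\label{range}
\prod_{j\in J_i}D_j\le X^{r_i}/Z\qquad(1\le i\le k).
\end{equation}
Let $c(\fd)=\prod_jc_j(\fd_j)$, where $|c_j|\le1$ and $c_j$ is supported on
ideals of norm at most $D_j$. Then, uniformly for boxes $\cB\subset[-X,X]^n$,
moduli $q\le\cL^A$ and $\ba\in\Z^n$,
\[
\sum_{\substack{\x\in\cB\cap(\ba+q\Z^n)\\F(\x)\neq0}}\ \sum_{\fd\mid\ell(\x)}c(\fd)
=\vol(\cB)\sum_\fd c(\fd)\rho(\fd;q,\ba)+O_{A,\ve}(X^n\cL^{-A}).
\]
\end{thm}

Condition \eqref{range} constrains each $G_i$ separately. Thus $\Nm\fd$ can be an
arbitrarily large power of $X$, in which case most of the lattices $\Lambda(\fd)$
contain no point of the sum.

The Cauchy--Schwarz inequality and the inverse theorem for Gowers norms reduce
Theorem~\ref{level} to a question about one form $G_i$: can a weighted sum of
sublattices of $\Z^{r_i}$ correlate with a nilsequence? Each lattice may have only
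$X^{o(1)}$ points in the relevant box, and we do not know how the lattices are
distributed. The main observation is that this knowledge is unnecessary. The
divisor bound forces the lattices to cover a large part of the box, and a
polynomial that varies slowly modulo $1$ on each of them must then be close to a
rational polynomial. This is Lemma~\ref{key}. Its proof follows the plan of the
Type I estimate of Green and Tao \cite{GT3}, with the covering argument as the new
step. As in Leng \cite{Le}, quasi-polynomial bounds allow us to dispense with a
transference principle.

The saving of any power of $\cL$ makes oscillating divisor sums accessible. Fix
$q\ge1$ and $\ba\in\Z^n$ with $v_p(F_0(\ba))<v_p(q)$ for all $p\mid q$. The part
of $\ell(\x)$ above $q$ is then constant for $\x\equiv\ba\pmod q$. Let
$\fn_j(\x)$ be the part of $\ell_j(\x)$ prime to $q$. Let $\psi_j$ be the trivial
character, or the character of a quadratic extension of $K_j$ unramified at the
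finite primes not dividing $q$. We set $\psi_j=0$ on ideals not prime to $q$ and
put $\psi(\fd)=\prod_j\psi_j(\fd_j)$. Let $J_0$ be the set of $j$ for which
$\psi_j$ is trivial, and $m_0=\#J_0$. Consider
\[
S(X)=\sum_{\substack{\x\in X\cR\cap(\ba+q\Z^n)\\F(\x)\ne0}}(1*\psi)(\ell(\x)),
\qquad
\sigma_p=\Big(1-\frac1p\Big)^{m_0}\int_{\Z_p^n}(1*\psi)(\ell(\x)_p)\,d\x,
\]
where $\ell(\x)_p$ is the part of $\ell(\x)$ above $p$.

\begin{thm}\label{twisted}
Suppose that $\deg G_i<2r_i$ for all $i$, and that $\psi_j(\fn_j(\x))=1$ for all
$j$ and all $\x$ occurring in $S(X)$. Then
\[
S(X)=\frac{2^{m-m_0}}{q^n}\Big(\prod_{j\in J_0}d_j\Big)\Big(\prod_p\sigma_p\Big)
\vol(\cR)X^n\cL^{m_0}+O\big(X^n\cL^{m_0-1}\log\cL\big).
\]
The product $\prod_p\sigma_p$ converges. It is positive if every prime dividing
all values of $F_0$ divides $q$.
\end{thm}

We deduce two statements about rational points, by the descent method used in
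\cite{BMS} for linear forms.

\begin{cor}\label{cor1}
Suppose that $\deg G_i<2r_i$ for all $i$, and let $a_j,b_j\in K_j^*$. The
$\Q$-variety
\begin{equation}\label{torsor}
\ell_j(\x)=b_j(u_j^2-a_jv_j^2)\ne0\qquad(1\le j\le m),
\end{equation}
in the unknowns $\x\in\Q^n$ and $u_j,v_j\in K_j$, satisfies the Hasse principle
and weak approximation.
\end{cor}

\begin{cor}\label{cor2}
Suppose that $\deg G_i<2r_i$ for all $i$. Let $\mathcal X$ be a smooth projective
$\Q$-variety birational to a conic bundle over affine $n$-space whose generic
fibre has Brauer class
\[
\alpha=\alpha_0+\sum_{j=1}^m\cores_{K_j/\Q}(a_j,\ell_j(\x)),\qquad
\alpha_0\in\Br\Q,\quad a_j\in K_j^*.
\]
Then $\mathcal X(\Q)$ is dense in the Brauer--Manin set of $\mathcal X$. In
particular this holds for the smooth projective models of $u^2-av^2=F(\x)$, for
any $a\in\Q^*$.
\end{cor}

Here $F$ may be the product in \eqref{example}, formed with any number of
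separable binary cubic forms. We have not been able to allow $\deg G_i=2r_i$ in
Theorem~\ref{twisted} or its corollaries.

Section~\ref{s:rho} contains the local estimates and some upper bounds.
Section~\ref{s:const} evaluates the main terms as products of local densities.
Theorem~\ref{level} is proved in Section~\ref{s:level}. Theorems~\ref{twisted}
and~\ref{main} are derived from it in Sections~\ref{s:twisted} and~\ref{s:main},
and the corollaries in Section~\ref{s:cor}.

\section{Properties of the function $\rho$}\label{s:rho}

Put $\beta=1/(20d)$. The letter $B$ denotes an arbitrary positive constant. There
are at most $(\nu+1)^d$ ideals of norm $p^\nu$, and an ideal $\fn$ has
$\tau(\fn)\le\tau(\Nm\fn)^d$ divisors. A function of ideals is called
multiplicative if it is so on ideals of coprime norms. The Chinese remainder
theorem shows that $\rho$ is multiplicative.

\begin{lem}\label{local}
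If $p$ is large and $\Nm\fd=p$, then $\rho(\fd)=1/p$. For every prime $p$,
\[
\sum_{\nu\ge2}\nu^Bp^{\beta\nu}\sum_{\Nm\fd=p^\nu}\rho(\fd)\ll_B p^{-3/2}.
\]
\end{lem}

\begin{proof}
Let $\Nm\fd=p^\nu$ with $p$ large, and fix a prime $\mathfrak P\mid p$ of a
splitting field of $F_0$. The $d$ linear factors of $F_0$ remain non-zero and
pairwise non-proportional modulo $\mathfrak P$. If $\fd$ is a power of a prime of
degree one, then $\ell$ maps $\Z^n$ onto the cyclic quotient by $\fd$, so
$\rho(\fd)=p^{-\nu}$. Otherwise two of the linear factors vanish modulo
$\mathfrak P$ on $\Lambda(\fd)$, so $\rho(\fd)\le p^{-2}$. Hence
$\rho(\fd)\ll p^{-2}$ for all $p$ and all $\nu\ge2$.

Now fix $\x_0$ with $F_0(\x_0)\ne0$ and put $\delta=\det\Lambda(\fd)$. Since
$\delta\x_0\in\Lambda(\fd)$, we have $\Nm\fd\mid\delta^dF_0(\x_0)$, whence
$\rho(\fd)\ll p^{-\nu/d}$. The two bounds give
$\rho(\fd)\ll p^{-3/2-\nu/(4d)}$ for $\nu\ge2$, which suffices.
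\end{proof}

It follows that
\begin{equation}\label{sumrho}
\sum_{\Nm\fd\le X^B}\rho(\fd)\,\tau(\Nm\fd)^B\,2^{\beta\Omega(\Nm\fd)}\ll\cL^{O_B(1)}.
\end{equation}
If $\rho_0(a)$ is the density of those $\x$ with $a\mid F_0(\x)$, the lemma also gives
\begin{equation}\label{rho0}
\rho_0(p)=\frac{\#\{\fd:\Nm\fd=p\}}p+O(p^{-3/2}),\qquad
\rho_0(p^\nu)\ll p^{-3/2-\beta\nu}\quad(\nu\ge2).
\end{equation}
From now on, sums over $\x$ omit the zeros of $F$. Landreau's inequality
\cite{La}, in the form
$\tau(a)^B\ll\sum_{b\mid a,\,b\le a^{1/d}}\tau(b)^{O_B(1)}$, combines with
\eqref{rho0} to give
\begin{equation}\label{moment}
\sum_{|\x|\le Y}\tau(|F_0(\x)|)^B\ll Y^n(\log 2Y)^{O_B(1)}\qquad(Y\ge2).
\end{equation}
By the Cauchy--Schwarz inequality, any set $\mathcal E$ of $O(\theta X^n)$ integer
points in $[-X,X]^n$ therefore satisfies
\begin{equation}\label{discard}
\sum_{\x\in\mathcal E}\tau(|F_0(\x)|)^B\ll\theta^{1/2}X^n\cL^{O_B(1)}.
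\end{equation}
These estimates apply equally to a single form $G_i$ on $\Z^{r_i}$. We put
\[
\kappa=(\log\cL)^2,\qquad z=X^{1/\kappa}.
\]

\begin{lem}\label{typical}
Let $A>0$. For all but $O(X^n\cL^{-A})$ points $|\x|\le X$, the integer $F_0(\x)$
is non-zero and has the following properties, prime factors being counted with
multiplicity:
\begin{enumerate}
\item[(i)] at most $\ve\log\cL$ of its prime factors exceed $z$;
\item[(ii)] it has at most $\kappa$ prime factors;
\item[(iii)] the product of its prime factors up to $z$ is at most $X^{1/4}$.
\end{enumerate}
\end{lem}

\begin{proof}
There are $O(X^{n-1})$ zeros. Since $|F_0(\x)|\le X^{d+1}$, the
$\lfloor t/(d+1)\rfloor$ smallest among any $t$ prime factors have product at most
$X$. So if (i) fails, $F_0(\x)$ has a divisor $a\le X$ composed of
$\gg\ve\log\cL$ primes exceeding $z$. If (ii) fails, it has a divisor $a\le X$
with $\Omega(a)\gg\kappa$. If (iii) fails, it has a divisor $a\in(X^{1/4},X]$
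composed of primes up to $z$.

Each $a\le X$ divides $F_0(\x)$ for $O(X^n\rho_0(a))$ points. We sum over $a$ by
Rankin's trick, with the respective weights $\lambda^{\Omega(a)}$,
$2^{\beta\Omega(a)/2}$ and $a^{1/\log z}$, where $\lambda$ is a large constant. By
\eqref{rho0} the Euler products are at most $\kappa^{O_\lambda(1)}$, $\cL^{O(1)}$
and $\cL^{O(1)}$. The savings are $\cL^{-c\ve\log\lambda}$, $e^{-c\kappa}$ and
$e^{-\kappa/4}$, with $c=c(d)>0$.
\end{proof}

For an ideal $\fa$ of a number field $K$, Hooley's function is
\[
\Delta(\fa)=\max_{u\in\R}\#\{\mathfrak b\mid\fa: e^u<\Nm\mathfrak b\le e^{u+1}\}.
\]
A theorem of de la Bret\`eche and Tenenbaum \cite[Theorem 1.1]{So} gives
$\sum_{\Nm\fa\le Y}\Delta(\fa)\ll_{K,\ve}Y(\log Y)^\ve$. The next bound is of the
type introduced by Nair and Tenenbaum \cite{NT}. Its proof is short because we
can afford to lose $\cL^{O(\ve)}$.

\begin{lem}\label{hooley}
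Fix $j$. Let $w^*(\fn)$ be the number of divisors of the squarefull part of
$\Nm\fn$, and put $\Psi(\fn)=w^*(\fn)\Delta(\fn_j)\prod_{l\ne j}\tau(\fn_l)$. Then
\[
\sum_{|\x|\le X}\Psi(\ell(\x))\ll X^n\cL^{m-1+4\ve}.
\]
\end{lem}

\begin{proof}
By \eqref{discard} we may assume (i) and (iii) of Lemma~\ref{typical}. Let $\fs$
be the part of $\ell(\x)$ above the primes up to $z$. Then $\Nm\fs\le X^{1/4}$ and
$\Psi(\ell(\x))\le4^{\ve\log\cL}\Psi(\fs)\le\cL^{2\ve}\Psi(\fs)$. The points with
given $\fs$ lie in $\Lambda(\fs)$ and satisfy $p\nmid F_0(\x)$ for all $p\le z$
not dividing $\Nm\fs$. Apply the upper bound sieve in each residue class modulo
$\Nm\fs$. For a suitable constant $p_0$, the number of these points is
\[
\ll X^n\rho(\fs)\prod_{\substack{p_0<p\le z\\p\nmid\Nm\fs}}(1-\rho_0(p))
\ll X^n\rho(\fs)\cL^{-m+\ve},
\]
by \eqref{rho0} and the prime ideal theorem.

Write $\fs=\fs'\fs''$, where $\Nm\fs'$ is squarefree, $\Nm\fs''$ is squarefull,
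and the two norms are coprime. We have $\rho(\fs')\ll1/\Nm\fs'$ and
$\Psi(\fs)\le\tau(\Nm\fs'')^{d+1}\Psi(\fs')$. The sum over $\fs''$ converges by
Lemma~\ref{local}. Hence
\[
\sum_\fs\Psi(\fs)\rho(\fs)\ll\sum_{\Nm\fa_j\le X}\frac{\Delta(\fa_j)}{\Nm\fa_j}
\prod_{l\ne j}\sum_{\Nm\fa_l\le X}\frac{\tau(\fa_l)}{\Nm\fa_l}\ll\cL^{2m-1+\ve}.
\qedhere
\]
\end{proof}

\section{Interpretation of the constant}\label{s:const}

We shall cut off divisors with the function
\[
V(t)=\min\{1,\max\{0,(1-\log t)/2\}\}\qquad(t>0).
\]
It is non-increasing, Lipschitz in $\log t$, zero for $t\ge3$, and satisfies
$V(t)+V(1/t)=1$.

Let $h$ be a multiplicative function supported on ideals of squarefull norm, with
$|h(\fe)|\le\tau(\Nm\fe)^B$. For $\mathbf Y=(Y_1,\dots,Y_m)$ define
\begin{align*}
M(\mathbf Y;h)&=\sum_{\fd,\fe}\psi(\fd)h(\fe)\rho(\fd\cap\fe)
\prod_{j=1}^mV(\Nm\fd_j/Y_j),\\
\sigma_p(h)&=\Big(1-\frac1p\Big)^{m_0}\int_{\Z_p^n}
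(1*h)(\ell(\x)_p)\,(1*\psi)(\ell(\x)_p)\,d\x .
\end{align*}
If $h=\delta$ is the identity for convolution, then $\sigma_p(h)=\sigma_p$.

\begin{lem}\label{constant}
For $X^{1/4}\le Y_j\le X^d$ we have
\[
M(\mathbf Y;h)=\prod_p\sigma_p(h)\prod_{j\in J_0}\log Y_j+O(\cL^{m_0-1}).
\]
The product over $p$ converges, and vanishes only if one of its factors does.
\end{lem}

\begin{proof}
For $\fd$ of $p$-power norm put
$u_p(\fd)=\psi(\fd)\sum_\fe h(\fe)\rho(\fd\cap\fe)$, where $\fe$ also has
$p$-power norm. Then $M(\mathbf Y;h)=\sum_\fd u(\fd)\prod_jV(\Nm\fd_j/Y_j)$ with
$u(\fd)=\prod_pu_p(\fd_p)$. Let $v(\fd)=\psi(\fd)/\Nm\fd$. Lemma~\ref{local} gives
\[
\sum_{\Nm\fd\mid p^\infty}|u_p(\fd)-v(\fd)|(\Nm\fd)^\beta\ll p^{-3/2}.
\]
Therefore $u=g*v$, where $\sum_\fd|g(\fd)|(\Nm\fd)^\beta<\infty$ and
\begin{equation}\label{sumg}
\sum_\fd g(\fd)=\prod_p\Big(\sum_{\Nm\fd\mid p^\infty}u_p(\fd)\Big)
\prod_{j=1}^mL_p(1,\psi_j)^{-1}.
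\end{equation}
Here $L_p$ is the Euler factor above $p$, and the product converges absolutely.
The inner sum in \eqref{sumg} is the integral in the definition of $\sigma_p(h)$.

Let $\gamma_j$ be the residue of $L(s,\psi_j)$ at $s=1$ if $j\in J_0$, and its
value there otherwise. Then $\gamma_j\neq0$. For $Y\ge1$, the sum
$\sum_\fa\psi_j(\fa)V(\Nm\fa/Y)/\Nm\fa$ equals $\gamma_j\log Y+O(1)$ in the first
case and $\gamma_j+O(Y^{-c})$ in the second, for some $c>0$. We insert this in the
convolution $g*v$. The values $g(\fd)$ with $\Nm\fd>X^{1/8}$ contribute
$O(X^{-\beta/8}\cL^m)$, and so
\[
M(\mathbf Y;h)=\Big(\sum_\fd g(\fd)\Big)\prod_{j=1}^m\gamma_j
\prod_{j\in J_0}\log Y_j+O(\cL^{m_0-1}).
\]
Finally, Mertens' theorem for number fields and Hecke characters gives
$\prod_j\gamma_j=\prod_p(1-1/p)^{m_0}\prod_jL_p(1,\psi_j)$.
\end{proof}

\section{Proof of Theorem \ref{level}}\label{s:level}

Call a quantity \emph{tame} if it is at most $\exp((\log\cL)^{O(1)})$. We write
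$U\lessapprox U'$ if $U\le QU'$ with $Q$ tame. The exponents implicit in a
conclusion may depend on the fixed data and on the exponents in the hypotheses.
The number
\[
R=\exp(\cL^{\ve/2})
\]
exceeds any given tame quantity when $X$ is large. A \emph{cell} in $\Z^r$ is the
intersection of a box lying in $|\y|\ll X$ with a class $\ba+q\Z^r$ of tame
modulus $q$.

\subsection{Nilsequences}
We use the terminology of \cite[\S2]{Le}. A nilsequence on $\Z^r$ is a function
$\Theta(\y)=\Phi(g(\y)\Gamma)$, where $H/\Gamma$ is a filtered nilmanifold, $g$ is
a polynomial sequence in $H$, and $\Phi$ is Lipschitz. Suppose that $H$ has step
$t$, and let $H_{(t)}$ be the last non-trivial term of its lower central series.
Then $\Phi$ has \emph{vertical frequency} $\xi:H_{(t)}\to\R$ if
$\Phi(ux)=e^{2\pi i\xi(u)}\Phi(x)$ for $u\in H_{(t)}$. Nilsequences of step $0$
are constants. For a real polynomial $P(\bn)=\sum_\alpha p_\alpha\binom{\bn}{\alpha}$
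one puts
\[
\|P\|_{C^\infty[\mathbf N]}=\max_{\alpha\ne0}\mathbf N^\alpha\|p_\alpha\|,
\]
where $\|\cdot\|$ is the distance to $\Z$. We write $C^\infty[X]$ when all the
$N_i$ equal $X$. We say that horizontal characters $\eta_1,\dots,\eta_u:H\to\R$
are \emph{adapted to} $\xi$ if $\xi$ vanishes on every commutator
$[\dots[w_1,w_2],\dots,w_t]$ of elements of $\bigcap_l\ker\eta_l$.

We quote three results. Their implied constants depend only on the degree $s$
and on $r$.

\begin{enumerate}
\item[(N1)] (Leng, Sah and Sawhney \cite[Theorem 1.2]{LSS}.) Let $0<\delta<1/10$
and let $f:[N]\to\mathbb C$ satisfy $|f|\le1$ and $\|f\|_{U^{s+1}[N]}\ge\delta$.
There is a nilsequence $\Theta$ of degree $s$ and dimension at most
$(\log1/\delta)^{O(1)}$, with complexity and Lipschitz norm at most
$M=\exp((\log1/\delta)^{O(1)})$, such that $|\sum_{a\le N}f(a)\Theta(a)|\ge N/M$.

\item[(N2)] (Leng \cite{Le}, main theorem.) Let $\Theta$ have dimension $D$,
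complexity and Lipschitz norm at most $M$, and vertical frequency $\xi\ne0$ of
size at most $M/\delta$, where $0<\delta<1/10$. Suppose that its mean on
$[N_1]\times\dots\times[N_r]$ has modulus at least $\delta$. Then, with
$M'=(M/\delta)^{O(D^{O(1)})}$, either $\min N_i\le M'$, or there are at most $D$
horizontal characters $\eta_l$ of size at most $M'$, adapted to $\xi$, with
$\|\eta_l\circ g\|_{C^\infty[\mathbf N]}\le M'$.

\item[(N3)] (\cite[Lemma A.6]{Le}.) With the same notation, any nilsequence of
dimension $D$, and of complexity and Lipschitz norm at most $M$, is uniformly
within $\delta$ of a sum of at most $M'$ nilsequences on the same nilmanifold,
each having a vertical frequency. Their frequencies and Lipschitz norms are at
most $M'$.
\end{enumerate}

A nilsequence is \emph{tame} if its degree is bounded, its dimension $D$ is at
most $(\log\cL)^{O(1)}$, and its complexity and Lipschitz norm are tame. A tame
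number raised to the power $D^{O(1)}$ is again tame. The following lemma is the
usual factorisation argument \cite[\S9]{GT2}. The complexity bounds for rational
subgroups, quotients, translates and periods that it uses all have the shape
$M^{O(D^{O(1)})}$, by \cite[Appendices A and B]{Le}.

\begin{lem}\label{step}
Let $\Theta$ be a tame nilsequence of step $t\ge1$ with vertical frequency $\xi$.
Suppose that there are horizontal characters $\eta_l$ of tame size, adapted to
$\xi$, with $\|\eta_l\circ g\|_{C^\infty[X]}\lessapprox1$. Let $Q$ be tame. Then
every cell is a disjoint union of tamely many cells, on each of which $\Theta$ is
within $1/Q$ of a tame nilsequence of step less than $t$.
\end{lem}

\begin{proof}
In Mal'cev coordinates $g(\y)$ is $\sum_\alpha\mathbf t_\alpha\binom{\y}{\alpha}$,
where $\mathbf t_\alpha$ lies in the coordinate subspace attached to the
$|\alpha|$th group of the filtration. The $\eta_l$ are integral linear forms in
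these coordinates, and $\|\eta_l(\mathbf t_\alpha)\|\lessapprox X^{-|\alpha|}$.
Apply Cramer's rule to a maximal set of the $\eta_l$ that is independent on this
subspace. It expresses $\mathbf t_\alpha$ as a sum of three vectors of the
subspace: one of size $\lessapprox X^{-|\alpha|}$, one killed by all the $\eta_l$,
and one with rational coordinates of tame common denominator. The first and third
vectors define polynomial sequences $\epsilon$ and $\gamma$. We then have
$g=\epsilon g'\gamma$, where $g'$ is a polynomial sequence in the normal subgroup
$H'=\bigcap_l\ker\eta_l$.

The sequence $\gamma(\y)\Gamma$ has tame period, and $\epsilon$ changes by
$\lessapprox1/X$ between neighbouring points. We may therefore pass to tamely many
cells, on each of which $\gamma(\y)\Gamma=\gamma_0\Gamma$ and
\[
\big|\Theta(\y)-\Phi\big(\epsilon_0\gamma_0\cdot\gamma_0^{-1}g'(\y)\gamma_0\,\Gamma\big)\big|\le1/Q,
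\]
for elements $\epsilon_0,\gamma_0$ of tame size. The function
$x\mapsto\Phi(\epsilon_0\gamma_0x)$ on $H'/(H'\cap\Gamma)$ is invariant under the
$t$th term $H'_{(t)}$ of the lower central series of $H'$, because
$H'_{(t)}\subset H_{(t)}\cap\ker\xi$. It therefore descends to $H'/H'_{(t)}$,
which has step less than $t$.
\end{proof}

\subsection{Sums of lattices}
Let $\lambda_1\le\dots\le\lambda_r$ be the successive minima of a lattice
$\Lambda\subset\Z^r$ of rank $r$. Recall that
$\lambda_1\cdots\lambda_r\asymp\det\Lambda$. There is a reduced basis, that is, a
basis with $|\be_i|\asymp\lambda_i$ and
$|\sum n_i\be_i|\asymp\sum|n_i||\be_i|$ for all real $n_i$.

\begin{lem}\label{key}
Let $G$ be a fixed non-zero polynomial in $r$ variables. Let
$f=\sum_\iota c_\iota1_{\Lambda_\iota}$ be a finite sum over lattices
$\Lambda_\iota\subset\Z^r$ of rank $r$ such that
\begin{enumerate}
\item[(a)] $\sum_\iota|c_\iota|/\det\Lambda_\iota\lessapprox1$;
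\item[(b)] $\sum_\iota|c_\iota|1_{\Lambda_\iota}(\y)\lessapprox1$ whenever
$|\y|\ll X$ and $G(\y)\ne0$;
\item[(c)] $\lambda_r(\Lambda_\iota)\le X/R$ for all $\iota$;
\item[(d)] the periodic function $f$ has mean zero on every class $\ba+q\Z^r$
with $q\le R$.
\end{enumerate}
Then, for large $X$, no cell $\cC$ and tame nilsequence $\Theta$ satisfy
\begin{equation}\label{corr}
\Big|\sum_{\y\in\cC}f(\y)\Theta(\y)\Big|\gtrapprox X^r .
\end{equation}
\end{lem}

\begin{proof}
Write $\cC=\cB\cap(\ba+q\Z^r)$. We use induction on the step $t$ of $\Theta$. The
step is bounded, so all quantities remain tame.

For $t=0$, tile $\R^r$ by fundamental parallelepipeds of $q\Lambda_\iota$ of
diameter $O(qX/R)$. This shows that $\#(\Lambda_\iota\cap\cC)$ equals $\vol(\cB)$
times the density of $\Lambda_\iota\cap(\ba+q\Z^r)$, with an error
$O(qX^r/(R\det\Lambda_\iota))$. By (a) and (d) we get
$|\sum_{\cC}f|\lessapprox X^r/R$, contrary to \eqref{corr}.

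Let $t\ge1$ and assume \eqref{corr}. By (a) and (c),
$\sum_\cC|f|\lessapprox X^r$. By (N3) we may thus assume that $\Theta$ has a
vertical frequency $\xi$ of tame size. It suffices to verify the hypothesis of
Lemma~\ref{step}, since \eqref{corr} then holds on some smaller cell with a
nilsequence of smaller step. If $\xi=0$ the empty set of characters will do, so
suppose that $\xi\ne0$.

\smallskip
\emph{Step 1: one lattice at a time.} By (a) and \eqref{corr}, there is a set $I$
of indices with
\begin{equation}\label{mass}
\sum_{\iota\in I}\frac{|c_\iota|}{\det\Lambda_\iota}\gtrapprox1
\end{equation}
such that $|\sum_{\Lambda_\iota\cap\cC}\Theta|\gtrapprox X^r/\det\Lambda_\iota$
for $\iota\in I$. Fix $\iota\in I$ and a reduced basis of $\Lambda_\iota$. For a
large tame $Q$, tile $\Lambda_\iota\cap(\ba+q\Z^r)$ by progressions
\[
\Big\{\y_0+q\sum_in_i\be_i:1\le n_i\le N_i\Big\},\qquad
\y_0\in\Lambda_\iota,\quad N_i=\Big\lfloor\frac X{qQ|\be_i|}\Big\rfloor .
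\]
The tiles that meet $\cB$ without lying in it contain
$O(X^r/(Q\det\Lambda_\iota))$ points in all. Hence the mean of $\Theta$ on some
tile inside $\cB$ has modulus $\gtrapprox1$. By (c) we have $N_i\gtrapprox R$, so
the second alternative of (N2) holds. It gives horizontal characters
$\eta_1,\dots,\eta_u$ of tame size, adapted to $\xi$, with
\begin{equation}\label{smooth}
\Big\|\eta_l\circ g\Big(\y_0+q\sum_in_i\be_i\Big)\Big\|_{C^\infty[\mathbf N]}\lessapprox1 .
\end{equation}
The number of possible tuples $(\eta_l)$ is tame. We shrink $I$, preserving
\eqref{mass}, so that the tuple is the same for all $\iota\in I$.

\smallskip
\emph{Step 2: moving to the origin.} Fix $l$ and let $P=\eta_l\circ g$, a real
polynomial of degree at most $s$, say. By \eqref{smooth},
\[
P\Big(\y_0+q\sum_in_i\be_i\Big)=P_1(\bn)+P_2(\bn),
\]
where $P_1$ is an integer combination of the $\binom{\bn}{\alpha}$, and the
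coefficient of $\binom{\bn}{\alpha}$ in $P_2$ has modulus
$\lessapprox\mathbf N^{-\alpha}$ for $\alpha\ne0$. This identity holds for all
real $\bn$. A point $\y\in\Lambda_\iota$ with $|\y|\le X$ corresponds to some
$\bn\in q^{-1}\Z^r$ with $|n_i|\lessapprox N_i$. At such a point $q_1P_1(\bn)$ is
an integer, where $q_1=s!\,q^s$. In this range we also have
$|\partial P_2/\partial n_i|\lessapprox1/N_i$, and the coordinates $n_i$ of $\y$
and of $\mathbf0$ differ by $\lessapprox N_i|\y|/X$. Consequently
\begin{equation}\label{near}
\|q_1(P(\y)-P(\mathbf0))\|\lessapprox|\y|/X
\qquad\Big(\y\in\bigcup_{\iota\in I}\Lambda_\iota,\quad|\y|\le X\Big).
\end{equation}

\smallskip
\emph{Step 3: covering.} Let $Y=X/Q'$ with $Q'$ tame. By (c), each
$\Lambda_\iota$ has $\gg Y^r/\det\Lambda_\iota$ points in $[1,Y]^r$ at which $G$
does not vanish. We multiply by $|c_\iota|$, sum over $\iota\in I$, and use (b)
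and \eqref{mass}. It follows that $\bigcup_{\iota\in I}\Lambda_\iota$ contains at
least a proportion $\theta\gtrapprox1$ of the integer points of $[1,Y]^r$.

The bound $\theta$ does not depend on $Q'$. We can therefore choose a tame $Q'$
for which the left side of \eqref{near} is at most $\theta/10$ at all these
points. The values of $q_1P$ on $[1,Y]^r$ then have discrepancy at least
$\theta/2$ modulo $1$. By the Erd\H os--Tur\'an inequality there is a tame integer
$q_2\ge1$ with
\[
\Big|\sum_{\y\in[1,Y]^r}e^{2\pi iq_1q_2P(\y)}\Big|\gtrapprox Y^r .
\]
Weyl's inequality, which is (N2) for $H=\R$, gives a tame integer $q_3\ge1$ with
$\|q_3P\|_{C^\infty[Y]}\lessapprox1$. Since $X/Y$ is tame, we also have
$\|q_3P\|_{C^\infty[X]}\lessapprox1$. Replacing $\eta_l$ by $q_3\eta_l$ does not
change its kernel. Doing this for each $l$ gives the hypothesis of
Lemma~\ref{step}.
\end{proof}

\subsection{The Cauchy--Schwarz inequality}
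The next lemma is a version of the generalised von Neumann theorem of \cite{GT1}.

\begin{lem}\label{neumann}
Let $f_i:\Z^{r_i}\to\mathbb C$ be supported on $|\y|\ll X$, with
$|f_i|\lessapprox1$. Suppose that
$|\sum_{\x\in\cC}\prod_if_i(\phi_i\x)|\gtrapprox X^n$, the sum being over all
points of a cell $\cC$. Then for each $i$ there is a tame nilsequence $\Theta$
with $|\sum_\y f_i(\y)\Theta(\y)|\gtrapprox X^{r_i}$.
\end{lem}

\begin{proof}
Take $i=1$. Choose a prime $M\asymp X$ such that $\cC$ and all the supports lie
within distance $M/10$ of the origin, as do the sets $\phi_i(\cC)$, and work in
$W=(\Z/M\Z)^n$. The cell is a product of arithmetic progressions, so the Fourier
coefficients of $1_\cC$ have $\ell^1$-norm $O(\cL^n)$. Hence there is a character
$\chi$ of $W$ such that the mean of $\chi(\x)\prod_if_i(\phi_i\x)$ has modulus
$\gtrapprox1$.

For $j\ge2$ the $j$th factor is invariant under $W_j=\ker\phi_j\subset W$. Apply
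the Cauchy--Schwarz inequality along $W_2,\dots,W_k,W,W$ in turn. This eliminates
$f_2,\dots,f_k$ and $\chi$, and leaves the average of the $(k+1)$-fold
multiplicative derivative of $f_1\circ\phi_1$ along these subgroups. By (H2),
$\phi_1$ maps each of them onto $(\Z/M\Z)^{r_1}$. Thus
$\|f_1\|_{U^{k+1}((\Z/M\Z)^{r_1})}\gtrapprox1$.

On the support of $f_1$, reduction modulo $M$ and the map
$\y\mapsto y_1+My_2+\dots+M^{r_1-1}y_{r_1}$ are both Freiman isomorphisms of
order $2$. They therefore preserve the parallelepipeds that define the Gowers
norm. We apply (N1) on an interval of length $M^{r_1}$ and pull the nilsequence
back to $\Z^{r_1}$.
\end{proof}

\subsection{Conclusion}
Write $\fd=(\fa_1,\dots,\fa_k)$ with $\fa_i=(\fd_j)_{j\in J_i}$, and write
$c(\fa_i)=\prod_{j\in J_i}c_j(\fd_j)$. Let $\Lambda_i(\fa_i)\subset\Z^{r_i}$ and
$\rho_i(\fa_i)$ be the lattice and the density attached to $G_i$ alone. Thus
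$\Lambda(\fd)=\bigcap_i\phi_i^{-1}\Lambda_i(\fa_i)$. Only ideals with
$\Nm\fd_j\le D_j$ are considered below. Call $\fa_i$ \emph{good} if
\[
\Omega(\Nm\fa_i)\le\kappa\qquad\text{and}\qquad
\lambda_{r_i}(\Lambda_i(\fa_i))\le X/R .
\]

We first show that the other ideals contribute $O(X^n\cL^{-A})$ to each side of
the theorem. For those with $\Omega(\Nm\fa_i)>\kappa$, this follows on the left
from Lemma~\ref{typical}(ii) and \eqref{discard}, and on the right from
\eqref{sumrho}.

For the second condition we follow Daniel \cite{Da}; see also Maynard \cite{May}.
Put $r=r_i$ and $Y=XZ^{-1/r}$. By \eqref{range} and Minkowski's theorem, each
$\Lambda_i(\fa)$ has $\lambda_1\le Y$. Hence
\begin{equation}\label{daniel}
\sum_\fa\lambda_1(\Lambda_i(\fa))^{1-r}
\le\sum_{0<|\bv|\le Y}|\bv|^{1-r}\,\#\{\fa:\bv\in\Lambda_i(\fa)\}\ll Y\cL^{O(1)}.
\end{equation}
To justify the last bound, use \eqref{moment} when $G_i(\bv)\ne0$. A zero
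$\bv\neq\mathbf0$ of $G_i$ occurs only when $r=2$. It lies on one of at most four
lines and kills exactly one factor, which has $d_j=1$. Such $\bv$ contribute
$O(D_jX^{1/10})=O(X^{2/3})$ in all.

Call $\fa$ skew if $\lambda_r>X/R$. Since $\lambda_r/\det\ll\lambda_1^{1-r}$, we
deduce from \eqref{daniel} that
\[
\sum_{\fa\ \mathrm{skew}}\rho_i(\fa)\ll RZ^{-1/r}\cL^{O(1)}\ll R^{-1}.
\]
A lattice with $\lambda_1\le X$ has $O(X^r/\det+(X/\lambda_1)^{r-1})$ points with
$|\y|\ll X$. So the skew lattices cover $O(X^r/R)$ such points, which come from
$O(X^n/R)$ points $\x$. These are negligible on the left by \eqref{discard}. On
the right, the sum of $\rho(\fd)$ over $\fd$ with $\fa_i$ skew is the mean value
of $\sum1_{\Lambda(\fd)}$ over the same $\fd$. This function is supported on a set
of density $O(1/R)$, and its second moment is at most
$\sum_{\fd,\fd'}\rho(\fd\cap\fd')\ll\cL^{O(1)}$ by \eqref{sumrho}. Its mean is
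therefore $O(R^{-1/2}\cL^{O(1)})$.

Now write $\fa=\fa^\sharp\fa^\flat$, where $\fa^\sharp$ is the part above the
primes up to $R$. Put
\[
f_i=\sum_{\fa\ \mathrm{good}}c(\fa)1_{\Lambda_i(\fa)},\qquad
f_i^\sharp=\sum_{\fa\ \mathrm{good}}c(\fa)\rho_i(\fa^\flat)1_{\Lambda_i(\fa^\sharp)} .
\]
We check that $f_i-f_i^\sharp$ satisfies the hypotheses of Lemma~\ref{key} with
$G=G_i$. Condition (a) follows from \eqref{sumrho}. Condition (c) holds because
$\Lambda_i(\fa^\sharp)\supset\Lambda_i(\fa)$, and (d) is the Chinese remainder
theorem. For (b), an ideal of norm $X^{O(1)}$ has $O(\cL)$ prime divisors. It
therefore has at most $O(\cL)^\kappa$ divisors $\fa$ with
$\Omega(\Nm\fa)\le\kappa$, and this number is tame. For $f_i^\sharp$ there is a
further factor $\sum\rho_i(\fa^\flat)\ll\cL^{O(1)}$. In particular $f_i$ and
$f_i^\sharp$ are tamely bounded at the points $|\y|\ll X$ with $G_i(\y)\ne0$.

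Let $\cC=\cB\cap(\ba+q\Z^n)$. We claim that
\begin{equation}\label{replace}
\sum_{\substack{\x\in\cC\\F(\x)\ne0}}\Big(\prod_if_i(\phi_i\x)
-\prod_if_i^\sharp(\phi_i\x)\Big)\ll X^n\cL^{-A}.
\end{equation}
Otherwise, expand the difference as a telescoping sum and apply
Lemma~\ref{neumann} to the restrictions of the functions to
$\{|\y|\le CX,\ G_i(\y)\ne0\}$, for a large constant $C$. For some $i$, the
restriction of $f_i-f_i^\sharp$ then has correlation $\gtrapprox X^{r_i}$ with a
tame nilsequence. A lattice satisfying (c) contains $O(X^{r_i}/(R\det))$ zeros of
$G_i$ with $|\y|\le CX$, as one sees in a reduced basis. By (a), restoring these
zeros changes the correlation by $\lessapprox X^{r_i}/R$. This contradicts
Lemma~\ref{key} and proves \eqref{replace}.

If all the $\fa_i$ are good, then $\Nm\fd^\sharp\le R^{k\kappa}=X^{o(1)}$. Counting
in residue classes modulo $q\Nm\fd^\sharp$ gives
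\[
\sum_{\substack{\x\in\cC\\F(\x)\ne0}}\prod_if_i^\sharp(\phi_i\x)
=\vol(\cB)\sum_{\fa_i\ \mathrm{good}}c(\fd)\rho(\fd^\sharp;q,\ba)
\prod_i\rho_i(\fa_i^\flat)+O(X^{n-1/2}).
\]
We have $\rho(\fd;q,\ba)=\rho(\fd^\sharp;q,\ba)\rho(\fd^\flat)$. Moreover
$\rho(\fd^\flat)=\prod_i\rho_i(\fa_i^\flat)$ when $\Nm\fd^\flat$ is squarefree. By
Lemma~\ref{local}, the remaining $\fd$ contribute
$\ll X^n\cL^{O(1)}\sum_{p>R}p^{-3/2}$ with either density. This completes the
proof of Theorem~\ref{level}. \qed

\section{Proof of Theorem \ref{twisted}}\label{s:twisted}

After rescaling $X$ we may assume that $\cR\subset[-1,1]^n$. Since
$\psi_j(\fn_j(\x))=1$, complementary divisors of $\fn_j(\x)$ have the same
character value. Hence
\begin{equation}\label{hyperbola}
(1*\psi_j)(\ell_j(\x))=2\sum_{\fa\mid\ell_j(\x)}\psi_j(\fa)\,
V\Big(\frac{\Nm\fa}{\sqrt{\Nm\fn_j(\x)}}\Big).
\end{equation}

Let $\theta=\cL^{-B}$ with $B$ large, and tile $\R^n$ by cubes of side $\theta X$.
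Keep the cubes that lie in $X\cR$ and at whose centre $|F_0|\ge\theta^{1/2}X^d$.
The rest of $X\cR$ has volume $O(\theta^cX^n)$ and contains $O(\theta^cX^n)$
integer points, for some $c=c(F)>0$. It is negligible by \eqref{discard}.

On a retained cube $\cB$ we have
$\sqrt{\Nm\fn_j(\x)}=Y_j(1+O(\theta^{1/2}))$, where $Y_j$ depends only on $\cB$ and
\begin{equation}\label{Yj}
Y_j\ll X^{d_j/2},\qquad\log Y_j=\tfrac12d_j\cL+O(\log\cL).
\end{equation}
Replacing $\sqrt{\Nm\fn_j(\x)}$ by $Y_j$ in \eqref{hyperbola} changes $S(X)$ by
$O(\theta^{1/2}X^n\cL^{O(1)})$, by \eqref{moment} and the Lipschitz property of
$V$. We now apply Theorem~\ref{level} with
$c_j(\fa)=\psi_j(\fa)V(\Nm\fa/Y_j)$ and $D_j=3Y_j$. Condition \eqref{range} holds
because $\prod_{j\in J_i}D_j\ll X^{r_i-1/2}$. For $\fd$ prime to $q$ we have
$\rho(\fd;q,\ba)=q^{-n}\rho(\fd)$. The cube therefore contributes
\[
2^mq^{-n}\vol(\cB)M(\mathbf Y;\delta)+O(X^n\cL^{-A}).
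\]
Take $A$ large in terms of $B$, apply Lemma~\ref{constant} and \eqref{Yj}, and sum
over the $O(\theta^{-n})$ cubes. This gives the asymptotic formula.

The integrand defining $\sigma_p$ is non-negative. It equals $1$ if $p\mid q$, and
also wherever $p\nmid F_0(\x)$. The positivity statement thus follows from
Lemma~\ref{constant}. \qed

\section{Proof of Theorem \ref{main}}\label{s:main}

We take $q=1$ and all the $\psi_j$ trivial, so that $m_0=m$. Two further steps are
needed. We must pass from rational divisors to ideals, and we must remove the
divisors that fall just outside \eqref{range}.

Define a multiplicative function $w$ as follows. For $\Nm\fn=p^\nu$, let
$w(\fn)=1$ if $\nu\le1$, and otherwise let
\[
w(\fn)=\frac{1+\max\{0,\nu-v_p(c_0)\}}{\tau(\fn)} .
\]
Since $c_0$ is squarefull, we have
\begin{equation}\label{split}
\tau(|F(\x)|)=w(\ell(\x))\prod_{j=1}^m\tau(\ell_j(\x)),\qquad0\le w\le w^* .
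\end{equation}
Write $w=1*h$. Then $h$ is supported on ideals of squarefull norm, and
$|h(\fe)|\le2^d(\nu+1)$ for $\Nm\fe=p^\nu$. Also $h(\fp^\nu)=0$ for $\nu\ge1$ when
$\fp\nmid c_0$ is a prime of degree one.

Put
\[
\tau_j^*(\x)=2\sum_{\fa\mid\ell_j(\x)}
V\Big(\frac{Z^2\,\Nm\fa}{\sqrt{\Nm\fn_j(\x)}}\Big).
\]
By \eqref{hyperbola} we have $0\le\tau_j^*(\x)\le\tau(\ell_j(\x))$, and the
difference is $O(\cL^\ve\Delta(\ell_j(\x)))$. Lemma~\ref{hooley} and \eqref{split}
give
\begin{equation}\label{T1}
T(X)=\sum_{\x\in\Z^n\cap X\cR}\ \sum_{\fe\mid\ell(\x)}h(\fe)\prod_j\tau_j^*(\x)
+O(X^n\cL^{m-1+5\ve}).
\end{equation}

\begin{lem}\label{tail}
There is $c=c(d)>0$ with the following property. If $E=\cL^B$, then only
$O(X^nE^{-c})$ points $|\x|\le X$ admit a divisor $\fe\mid\ell(\x)$ with
$h(\fe)\ne0$ and $\Nm\fe>E$.
\end{lem}

\begin{proof}
Put $E_1=E^{1/(2d+2)}$. Suppose first that a prime $p>E_1$ divides $\Nm\fe$. The
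part of $\fe$ above $p$ is not a power of a prime of degree one. As in the proof of
Lemma~\ref{local}, two linear factors of $F_0$ vanish at $\x$ modulo a prime above
$p$. So $\x$ reduces modulo $p$ to a point of the scheme $F_0=\nabla F_0=0$, whose
generic fibre has codimension at least $2$. By the geometric sieve
\cite[Theorem 3.3]{Bh}, the number of $|\x|\le X$ that reduce to such a scheme
modulo some $p>E_1$ is $O(X^n/E_1+X^{n-1})$.

Suppose instead that every prime dividing $\Nm\fe$ is at most $E_1$. Remove prime
ideals from $\fe$ one at a time, removing a second one when this is needed to keep
the norm squarefull. Each step divides the norm by at most $E_1^{d+1}=E^{1/2}$. We
reach a divisor $\fe'$ of squarefull norm in $(E^{1/2},E]$. By Lemma~\ref{local},
the number of $\x$ with such a divisor is
$\ll X^n\sum\rho(\fe')\ll X^nE^{-\beta/2}$.
\end{proof}

By Lemma~\ref{tail} and \eqref{discard}, we may restrict \eqref{T1} to
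$\Nm\fe\le E$, where $E$ is a sufficiently large power of $\cL$. We then divide
$X\cR$ into cubes exactly as in Section~\ref{s:twisted}, and put
$\mathbf Y'=Z^{-2}\mathbf Y$. The numbers $D_j=3Y_j'$ satisfy \eqref{range},
because $\deg G_i\le2r_i$. Each $\Lambda(\fe)$ is a union of at most $E^n$ classes
modulo $\Nm\fe$. Applying Theorem~\ref{level} to each class, we find that a cube
$\cB$ contributes
\[
2^m\vol(\cB)\sum_{\Nm\fe\le E}\sum_\fd h(\fe)\rho(\fd\cap\fe)
\prod_jV(\Nm\fd_j/Y_j')+O(X^n\cL^{-A}),
\]
for any fixed $A$. By Lemma~\ref{local} and Rankin's trick, the double sum is
$M(\mathbf Y';h)+O(E^{-\beta}\cL^{O(1)})$. Since
$\log Y_j'=\frac12d_j\cL+O(\cL^\ve)$, Lemma~\ref{constant} yields
\[
T(X)=d_1\cdots d_m\vol(\cR)X^n\cL^m\prod_p\sigma_p(h)+O(X^n\cL^{m-1+5\ve}).
\]
Finally, the local form of \eqref{split} gives
\[
\sigma_p(h)=\Big(1-\frac1p\Big)^m\int_{\Z_p^n}\big(1+v_p(F(\x))\big)\,d\x
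=\Big(1-\frac1p\Big)^m\sum_{\nu\ge0}\frac{\rho_F(p^\nu)}{p^{n\nu}}>0 .
\]
Replacing $\ve$ by $\ve/5$ completes the proof. \qed

\section{Proof of the corollaries}\label{s:cor}

\subsection{Proof of Corollary \ref{cor1}}
Suppose that \eqref{torsor} has points everywhere locally. Let $\Sigma$ be a finite
set of places, and let $\x_v$ be the $\x$-coordinate of a given local point for
each $v\in\Sigma$. We enlarge $\Sigma$ to contain $\infty$, $2$, the primes
dividing all values of $F_0$, and the primes above which some $a_j$ or $b_j$ is
not a unit. The variety is stable under
$(\x,u_j,v_j)\mapsto(t^2\x,tu_j,tv_j)$, so we may assume that $\x_p\in\Z_p^n$ for
$p\in\Sigma$.

Let $q$ be a high power of the product of the primes in $\Sigma$, and let
$\ba\equiv\x_p\pmod{q\Z_p^n}$ for each of them. Let $\cR$ be a small ball around
$\x_\infty$, and let $\psi_j$ be the character of $K_j(\sqrt{a_j})/K_j$. Take
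$X=t^2$ with $t\equiv1\pmod q$ large. For every $\x$ occurring in $S(X)$, the
element $\ell_j(\x)/b_j$ is a local norm from $K_j(\sqrt{a_j})$ at all places above
$\Sigma$. Hilbert reciprocity then gives $\psi_j(\fn_j(\x))=1$.

By Theorem~\ref{twisted}, some such $\x$ has $(1*\psi)(\ell(\x))>0$. This means
that $\ell_j(\x)$ has even valuation at every inert prime outside $\Sigma$. Thus
$\ell_j(\x)/b_j$ is a norm everywhere locally, and hence globally by Hasse's
theorem. The point $\x/t^2$ is close to $\x_v$ for all $v\in\Sigma$. The fibre of
\eqref{torsor} above it is a product of Weil restrictions of conics with rational
points, and so satisfies weak approximation. The implicit function theorem
finishes the proof. \qed

\subsection{Proof of Corollary \ref{cor2}}
The class $\alpha$ vanishes over $\overline\Q$. So $\mathcal X$ is geometrically
rational, and $\Br\mathcal X$ is finite modulo constants. Choose a dense open set
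$U\subset\mathcal X$ that is also open in a smooth conic fibration over an open
subset of $\{F\ne0\}$. Let $(P_v)$ lie in the Brauer--Manin set and let $\Sigma$ be
a finite set of places. By the finiteness just noted, we may assume that $(P_v)$ is
an adelic point of $U$.

Harari's formal lemma \cite[Theorem 13.4.3]{CTS} gives an adelic point $(P_v')$ of
$U$, equal to $P_v$ for $v\in\Sigma$, that is orthogonal to the finitely many
classes $\cores_{K_j/\Q}(a_j,\ell_j(\x))\in\Br U$. Let $\x_v'$ be the image of
$P_v'$ in the base. The id\`ele $(\ell_j(\x_v'))_v$ of $K_j$ is then killed by the
character of $K_j(\sqrt{a_j})/K_j$. By class field theory it is the product of some
$b_j\in K_j^*$ and an idelic norm. With these $b_j$, the variety \eqref{torsor} has
a local point above each $\x_v'$.

At any point of \eqref{torsor}, the class $\alpha$ specialises to the constant
$\alpha_0+\sum_j\cores_{K_j/\Q}(a_j,b_j)$. This constant is locally trivial,
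because the conic above $\x_v'$ contains $P_v'$. It is therefore zero.
Corollary~\ref{cor1} gives a rational point of \eqref{torsor} whose
$\x$-coordinate is close to $\x_v'$ for all $v\in\Sigma$. The conic above it has a
rational point, so it satisfies weak approximation and contains rational points
close to the $P_v$ for $v\in\Sigma$.

The last assertion of the corollary follows from the identity
$(a,F)=(a,c_0)+\sum_j\cores_{K_j/\Q}(a,\ell_j)$. \qed

\end{document}
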